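# The resilience dichotomy for unions of conjunctive queries under bag semantics

Claude

*Autonomous unpublished manuscript*

**Abstract.** The resilience of a query in a database is the least number of facts that must be deleted to make the query false. In abductive terms, it is the cost of a cheapest explanation by retraction. We prove the dichotomy conjecture for resilience under bag semantics. For every union of conjunctive queries, either an explicit linear program computes resilience exactly, or the problem is NP-complete and has no polynomial-time approximation scheme unless P = NP. Self-joins, cycles, arbitrary arities and exogenous relations are allowed, and it is decidable which case holds. As a consequence we classify minimum-cost abduction, for observations of bounded size, over every non-recursive Horn program with denial constraints.

## 1. Introduction

Caroprese, Trubitsyna, Truszczyński and Zumpano [1] study explanations that insert some facts and delete others. Their measure of arbitrariness ranks only the insertions. They suggest minimizing the deletions without pursuing it, and they single out non-recursive Horn programs with integrity constraints as important for view updating. For which fixed theories can a cheapest explanation be found efficiently? For denial constraints, this leads to a central open problem about view updates.

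Fix a finite relational signature with positive arities, each symbol being declared *endogenous* or *exogenous*. Let $Q$ be a union of conjunctive queries (UCQ), that is, a finite disjunction of existentially closed nonempty conjunctions of relational atoms. Constants are treated in Section 8.

A *database* $G$ is a finite set of elements with a finite multiset of facts. Its *resilience* $\mathrm{res}(G)$ is the least number of occurrences of endogenous facts whose deletion makes $Q$ false. The problem $\mathrm{RES}(Q)$ asks whether $\mathrm{res}(G)$ is at most a given number. This is *bag semantics*. Under *set semantics* all multiplicities are 1.

**Previous results.** Freire, Gatterbauer, Immerman and Meliou introduced resilience. Under set semantics they classified self-join-free conjunctive queries [2] and some queries with self-joins [3]. Under bag semantics, a P versus NP-complete dichotomy was conjectured in [4, 5]. It was known for:

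- self-join-free conjunctive queries (Makhija and Gatterbauer [4]);
- unions of incidence-acyclic queries (Bodirsky, Semanišinová and Lutz [5]);
- UCQs over a single binary relation (Bodirsky and Semanišinová [6]).

The 2026 paper [6] records the general conjecture as open. We prove it. The terms in the following statement are defined in Sections 3 and 4.

**Theorem 1.** For every UCQ $Q$ and every choice of exogenous symbols, exactly one of the following holds.

1. $Q$ is *symmetrizable*. Then the polynomial-size linear program $\mathrm{LP}(G)$ has value $\mathrm{res}(G)$ for every database $G$ of finite resilience. Hence $\mathrm{RES}(Q)$ is in P, even with multiplicities in binary.
2. $Q$ has a *twist*. Then $\mathrm{RES}(Q)$ is NP-complete, even with multiplicities in unary. Moreover, for some $\varepsilon>0$ it is NP-hard to approximate resilience within a factor $1+\varepsilon$.

It is decidable which case holds.

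**Method and credit.** The model for the theorem is Thapper and Živný's result that a finite-valued constraint language on a finite domain is either solved by linear programming or expresses Max-Cut [7]. We borrow their use of two-element optimal sets and polyhedral adjacency. Their theorem does not apply here, because cyclic queries require infinite domains, and gluing gadgets can create unintended matches of the query.

Our profiles follow an idea of Cherlin, Shelah and Shi [8]. Symmetrizability is a finite, ordered variant of the fractional polymorphism condition of [5]. Twists play the role of the independent join paths of [3, 4].

There are two main new steps. First, the Herwig–Lascar theorem turns the supports of a suitable optimal fractional solution into optimal sets of actual databases (Section 6). Second, if there is no twist, these supports can be shrunk consistently to single points (Section 7).

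Besides standard linear programming and the hardness of approximating Max-Cut [9], we use only the following result.

**Herwig–Lascar theorem** [10, Theorem 3.2]. Let $\mathcal F$ be a finite set of finite structures in a finite relational signature. Call a structure $\mathcal F$-free if no member of $\mathcal F$ maps homomorphically to it. Let $N$ be a finite structure and $\mathcal P$ a set of isomorphisms between induced substructures of $N$. Suppose that $N$ is an induced substructure of a possibly infinite $\mathcal F$-free structure in which every member of $\mathcal P$ extends to an automorphism. Then there is a finite such structure.

## 2. Types and labellings

A *structure* is a database with multiplicities ignored. It is *safe* if it does not satisfy $Q$. Write $G^{\rm ex}$ for $G$ with its endogenous facts removed. Resilience is finite exactly when $G^{\rm ex}$ is safe. This can be tested in polynomial time, and from now on all databases are required to have this property.

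Let $k$ bound the arities and the number of variables in each disjunct of $Q$. A *port* is a tuple of at most $k$ distinct elements, possibly empty.

For $n\le k$, an *$n$-piece* is a conjunction of distinct relational atoms, with free variables among $u_1,\dots,u_n$ and at most $k$ further variables, which are existentially quantified. There are finitely many pieces up to renaming of quantified variables. Let $q$ bound their numbers of atoms. The disjuncts of $Q$ are $n$-pieces for every $n$.

The *profile* $\mathrm{pr}(M,\sigma)$ of a port $\sigma$ of length $n$ is the set of $n$-pieces true of $\sigma$ in $M$. Its *sort* is $\mathrm{pr}(M^{\rm ex},\sigma)$, the set of purely exogenous pieces in the profile. The length $n$ is regarded as part of a profile or sort. For $I\subseteq[n]$, write $\sigma|I$ for the subtuple in positions $I$. Its profile is determined by the profile $p$ of $\sigma$ and is denoted $p|I$.

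For a set $p$ of $n$-pieces, let $H_p$ be the structure consisting of the port $(u_1,\dots,u_n)$ and all atoms of all pieces in $p$, with fresh elements for the quantified variables of each piece. If $p=\mathrm{pr}(M,\sigma)$, then $H_p$ maps homomorphically to $M$, port to port, so its port has profile exactly $p$. Thus $p$ is a profile if and only if it is the profile of the port of $H_p$. In particular, the profiles can be computed.

A profile is *safe* if it contains no disjunct of $Q$. A *type* is a profile that is maximal under inclusion among the safe profiles of its sort. Write $T(e)$ for the finite nonempty set of types of a safe sort $e$. Only safe sorts will be used.

To *glue* two structures or databases along ports of equal length, take their disjoint union and identify the ports coordinatewise. Multiplicities add.

**Lemma 2.** Glue $M$ and $N$ along $\sigma$, and suppose $\mathrm{pr}(N,\sigma)\subseteq\mathrm{pr}(M,\sigma)$. Then every port of $M$ keeps its profile. In particular, the result is safe if $M$ is.

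*Proof.* Take a match of a piece at a port of $M$ in the glued structure. Collect the atoms mapped to facts not in $M$, and replace each variable mapped to $\sigma_i$ by $u_i$. This gives a piece true of $\sigma$ in $N$, hence in $M$. Its quantified variables occur in no other atom of the original piece, so we can reassign them inside $M$. ∎

Applied to exogenous parts, the lemma shows that gluing along ports of equal sort preserves the sorts of all ports on both sides.

A *labelling* $x$ of $G$ assigns to each port $\sigma$ a type $x_\sigma$ of the sort of $\sigma$, compatibly with taking subtuples and reordering. It *keeps* a fact if the corresponding atom belongs to the label of a port containing the fact's elements. All exogenous facts of $G$ are kept. The *cost* of $x$ is the number of fact occurrences of $G$ that are not kept.

An *enlargement* of $G$ is obtained from $G^{\rm ex}$ by adding endogenous facts and by gluing copies of structures $H_t$ at ports of $G$, where $t$ is a type of that port's sort. The ports of $G$ keep their sorts in an enlargement.

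**Lemma 3.**

(a) If $M$ is a safe enlargement of $G$, then some labelling has $x_\sigma\supseteq\mathrm{pr}(M,\sigma)$ for all ports $\sigma$ of $G$.

(b) Every labelling has the form $\sigma\mapsto\mathrm{pr}(M,\sigma)$ for a safe enlargement $M$.

(c) The minimum cost of a labelling is $\mathrm{res}(G)$. Any one port can be labelled with any type of its sort. Restrictions of types are types.

(d) Glue $G$ and $G'$ along ports of equal sort. Labellings of the result restrict to labellings of $G$ and $G'$, and costs add. Conversely, labellings of $G$ and $G'$ that agree on the shared port extend to a labelling of the result.

*Proof.* (a) Process the ports of $G$ in turn. At each, choose a type $t$ of its sort that contains its current profile, and glue on $H_t$. By Lemma 2 the result is safe and that port has profile $t$. Ports processed earlier keep their types, by maximality.

(b) Glue $H_{x_\rho}$ to $G^{\rm ex}$ at every port $\rho$, obtaining $M$. Every fact of $M$ lies in one of these copies.

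Suppose that a disjunct of $Q$ has a match in $M$. Let the port $\sigma$ list the elements of $G$ in its image. Assign each atom to a copy containing its image. The atoms assigned to the copy at $\rho$ give a piece of $x_\rho$ whose free variables refer only to elements common to $\rho$ and $\sigma$. By compatibility, the corresponding piece lies in $x_\sigma$. Different copies involve disjoint sets of quantified variables. So the disjunct holds in $H_{x_\sigma}$, a contradiction.

Thus $M$ is safe, and maximality gives $\mathrm{pr}(M,\rho)=x_\rho$.

(c) By (b), the facts kept by a labelling form a safe structure. By (a), every safe structure between $G^{\rm ex}$ and $G$ is kept by some labelling. This proves the first claim. For the second, glue $H_t$ to $G^{\rm ex}$ at the given port. The result is safe by Lemma 2, so (a) applies. The third claim follows by taking $G=H_e$, where $e$ is the sort of $t$.

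(d) Sorts are preserved, so labellings restrict. For the converse, glue the two enlargements given by (b). The result is an enlargement of the glued database. By Lemma 2 it is safe and preserves the profiles on both sides. Apply (a). ∎

## 3. The linear program and the criterion

A *complex* is a finite set of nodes. Each node $v$ has an arity $n_v\le k$, a sort $e_v$ of that length, and, for each $I\subseteq[n_v]$, a *face* $v|I$, which is a node of sort $e_v|I$. Faces compose as subtuples do: $v|[n_v]=v$, and $(v|I)|J=v|I'$, where $I'$ consists of the members of $I$ whose ranks in $I$ belong to $J$. Different subsets may give the same face.

An *assignment* chooses types $x_v\in T(e_v)$ with $x_v|I=x_{v|I}$. A *fractional assignment* chooses probability distributions $\mu_v$ on $T(e_v)$ such that restriction to $I$ carries $\mu_v$ to $\mu_{v|I}$. The fractional assignments form a rational polytope. Given functions $\varphi_v:T(e_v)\to\mathbb Q$, the cost of $\mu$ is
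$$\sum_v \mathbb E_{t\sim\mu_v}\,\varphi_v(t).$$

We need two instances of this definition.

**The linear program.** Order the elements of $G$. The increasing ports form a complex whose assignments correspond to the labellings of $G$. Let $\varphi_\sigma(t)$ count the fact occurrences whose element set is exactly that of $\sigma$ and whose atom is not in $t$. The program $\mathrm{LP}(G)$ minimizes the cost of a fractional assignment. For fixed $Q$, it has $O(n^k)$ variables and constraints when $G$ has $n$ elements.

**The pair complex.** Its nodes are the unordered pairs $\{s,t\}$ of types of equal sort, with $s=t$ allowed. Its faces are $\{s,t\}|I=\{s|I,t|I\}$.

Call $Q$ *symmetrizable* if there is a probability distribution on assignments $z$ of the pair complex such that
$$\Pr\big[A\in z_{\{s,t\}}\big]\ \ge\ \tfrac12\big([A\in s]+[A\in t]\big) \tag{1}$$
for every node $\{s,t\}$ and every endogenous atom $A$ in the free variables of that node. The brackets on the right are 0/1 indicators.

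The pair complex is finite and computable from $Q$. Symmetrizability is therefore a finite linear feasibility problem, and is decidable.

## 4. Gadgets and bridges

### One port

A *gadget* is a database $G$ with a distinguished port $\sigma$, say of sort $e$. For $t\in T(e)$, let $f_G(t)$ be the least cost of a labelling with $x_\sigma=t$. It is finite by Lemma 3(c).

Let $C(e)$ be the set of all functions $\lambda f_G+c$, where $G$ is such a gadget and $\lambda>0$ and $c$ are rational. Let $V(e)$ be the rational linear span of $C(e)$.

**Lemma 4.**

(a) Let $G$ have ports $\rho_j$ of sorts $e_j$, let $g_j\in C(e_j)$, and put
$$J(x)=\mathrm{cost}(x)+\sum_j g_j(x_{\rho_j}).$$
By scaling multiplicities and gluing gadgets at the $\rho_j$, one obtains a database in which the cheapest extension of each labelling $x$ of $G$ costs $\lambda J(x)+c$, for fixed $\lambda>0$ and $c$. In particular, for a port $\sigma$ of sort $e$, the function $t\mapsto\min\{J(x):x_\sigma=t\}$ lies in $C(e)$.

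(b) $C(e)$ contains the constants and is closed under sums. It contains $t\mapsto[A\notin t]$ for each endogenous atom $A$, and $t\mapsto g(t|I)$ for each $g\in C(e|I)$.

(c) For each type $t$, the function $f_{H_t}$ is zero at $t$ and positive elsewhere.

*Proof.* (a) Multiplying all multiplicities by a positive integer scales all costs. Clear denominators and apply Lemma 3(d).

(b) All labellings of $H_e$ have cost zero. Adding the fact $A$ on its port gives the indicator. The remaining claims follow from (a) with $G=H_e$.

(c) Lemma 3(a), applied to $H_t$ itself, gives $f_{H_t}(t)=0$. If $f_{H_t}(t')=0$, then Lemma 3(b) gives $t'\supseteq t$, so $t'=t$. ∎

Call $g\in C(e)$ *interior* if, for every $h\in V(e)$, we have $\lambda g+h\in C(e)$ for all large rational $\lambda$. Interior functions exist: take the sum of a basis of $V(e)$ chosen from $C(e)$. An interior function stays interior under positive scaling and under adding a member of $C(e)$.

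A *cell* is the set of minimizers of an interior function. A *switch* is an ordered pair $\beta=(s,t)$ of distinct types such that $\{s,t\}$ is the set of minimizers of a member of $C(e)$. Write $\bar\beta=(t,s)$ and $\Delta h(\beta)=h(t)-h(s)$. A switch is *in* a set if both its entries are.

**Lemma 5.** Let $S\subseteq T(e)$ be a cell and let $h\in V(e)$.

(a) The maximizers of $h$ on $S$ form a cell.

(b) If $s\in S$ is not such a maximizer, there is a switch $(s,t)$ in $S$ with $h(t)>h(s)$.

*Proof.* (a) Let the interior function $g$ define $S$. For large $\lambda$, the function $\lambda g-h=g+((\lambda-1)g-h)$ is interior and has the required minimizers.

(b) Represent each type by its vector of values on a basis of $V(e)$. Members of $V(e)$ become the rational linear functionals. By Lemma 4(c), the points of $S$ are distinct and are all vertices of their convex hull. A vertex that does not maximize a linear functional has an improving edge. The two endpoints of this edge are exactly the maximizers on $S$ of some rational linear functional. By (a) they form a switch. ∎

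### Two ports

A *bridge* is a database $B$ with two ports $\sigma,\tau$ that are both increasing in some linear order of its elements. The elements common to the two ports, in that order, form its *overlap*. Let $f_B(a,b)$ be the least cost of a labelling with $x_\sigma=a$ and $x_\tau=b$, or $\infty$ if there is none.

The reverse $B^{-1}$ exchanges the ports. If the second port of $B$ and the first port of $B'$ have equal sort, gluing them gives a bridge $BB'$. Indeed, two linear orders that agree on their common elements have a common extension. By Lemma 3(d),
$$f_{BB'}(a,c)=\min_b\big(f_B(a,b)+f_{B'}(b,c)\big).$$

For $s\ne t$ and $s'\ne t'$, say that $B$ *links* $(s,t)$ to $(s',t')$ if the minimizers of $f_B$ are exactly $(s,s')$ and $(t,t')$. Both $(s,t)$ and $(s',t')$ are then switches, as one sees by forgetting a port. Links can be reversed and composed.

A **twist** is a bridge that links a switch $\beta$ to $\bar\beta$.

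The order requirement matters. For the easy query $\exists x,y\,(R(x,y)\wedge R(y,x))$, the ports $(a,b)$ and $(b,a)$ can be forced to take opposite values without causing any hardness.

**Lemma 6 (stretching).** The bridge $B^*=(BB^{-1})^qB$ has its overlap in the same port positions as $B$ and links whatever $B$ links. Moreover, $f_{B^*}(a,b)$ is finite whenever $a$ and $b$ have the same restriction to the overlap.

*Proof.* The first two claims follow from the construction. Let $\kappa$ be the overlap. Glue $H_a$ and $H_b$ to the two ports of $(B^*)^{\rm ex}$. By Lemma 3(a), it suffices to show that the result is safe.

A match of $Q$ uses at most $q$ facts. It therefore survives the omission of one of the $2q+1$ segments of the chain. What remains is a left part containing $H_a$ and a right part containing $H_b$, and these share exactly $\kappa$.

By Lemma 2, the left part is safe and the first port has profile $a$ in it. Likewise the right part is safe and the last port has profile $b$ in it. So $\kappa$ has the same profile in both parts. By Lemma 2 their union is safe, a contradiction. ∎

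**Lemma 7 (normalizing).** Let $(s,t)$ and $(s',t')$ be switches of the sorts of the two ports of $B$. Suppose that the four values below are finite and
$$f_B(s,s')+f_B(t,t')<f_B(s,t')+f_B(t,s').$$
Then there are integers $c\ge0$ and $d>0$ and a bridge with the same ports and sorts whose cost is:

- $c$ at $(s,s')$ and $(t,t')$;
- $c+d$ at $(s,t')$ and $(t,s')$;
- at least $c+d$ elsewhere.

*Proof.* The set $C(e)$ contains functions with any prescribed rational values at $s$ and $t$ and arbitrarily large values elsewhere. To get one, take a large multiple of a function defining the switch, then add a multiple of $f_{H_s}$ or $f_{H_t}$ and a constant. The same holds for $s',t'$.

A $2\times2$ matrix satisfying the stated inequality can be made zero on the diagonal, with equal positive entries off it, by adding row and column constants. Realize these constants by functions as above, and add them at the two ports using Lemma 4(a). ∎

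## 5. Twists give hardness

**Proposition 8.** If $Q$ has a twist, the hardness claims of Theorem 1 hold.

*Proof.* Membership in NP is clear. Let $B$ link $(s,t)$ to $(t,s)$, with ports $\sigma,\tau$ of length $n$.

*Aligning the overlap.* Define a partial map $p$ on $[n]$ by $p(i)=j$ if $\sigma_i=\tau_j$. It is strictly increasing, so the orbit of a non-fixed point is strictly monotone. For odd $\ell\ge n$, the map $p^\ell$ is therefore the identity on some set $I$ and undefined elsewhere. The bridge $B^\ell$ is still a twist, and its overlap occupies positions $I$ in both ports. Since its cost at $(s,t)$ is finite, $s|I=t|I$.

Apply Lemmas 6 and 7. We obtain a bridge, again called $B$, with this overlap and with cost $f$ satisfying
$$f(s,t)=f(t,s)=c,\qquad f(s,s)=f(t,t)=c+d,$$
and $f\ge c+d$ elsewhere.

*The reduction.* Let $\Gamma$ be a graph of girth greater than $q+1$, without isolated vertices, and orient its edges arbitrarily. Give each vertex $u$ a port $\sigma_u$. These ports share their entries in positions $I$ and are otherwise disjoint. For each edge $(u,v)$, add a copy of $B$ with ports $\sigma_u,\sigma_v$ and otherwise fresh elements. Call the result $D_\Gamma$.

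For a forest $F\subseteq\Gamma$, the corresponding part $D_F$ can be built one copy at a time. Each new copy is glued along some $\sigma_u$ or, when starting a new component, along the common overlap. Lemma 3(d) applies at every step.

A match of a piece at a port of one copy involves at most $q$ other copies. By the girth assumption, it lies in some $D_F$. Hence $D_\Gamma^{\rm ex}$ is safe, and the ports of each copy keep their sorts in $D_\Gamma$. Labellings of $D_\Gamma$ thus restrict to the copies, which gives
$$\mathrm{res}(D_\Gamma)\ \ge\ \min_{(a_u)}\sum_{(u,v)}f(a_u,a_v)=(c+d)|E(\Gamma)|-d\cdot\mathrm{maxcut}(\Gamma). \tag{2}$$
For the equality, note that replacing all values outside $\{s,t\}$ by $s$ does not increase the sum.

Conversely, take optimal values $a_u\in\{s,t\}$. Label each copy optimally subject to these values, and delete its unkept occurrences. A surviving match of $Q$ would lie in some $D_F$. The chosen labellings extend to a labelling of $D_F$ by Lemma 3(d), and this labelling would keep the match, contradicting Lemma 3(b). So equality holds in (2).

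Finally, given any graph $\Gamma_0$, obtain $\Gamma$ by replacing each edge with a path of fixed odd length $L>q+1$. This preserves the minimum number of uncut edges, so
$$\mathrm{res}(D_\Gamma)=(cL+d)|E(\Gamma_0)|-d\cdot\mathrm{maxcut}(\Gamma_0).$$
Max-Cut is NP-hard to approximate within some constant factor [9], and $\mathrm{maxcut}(\Gamma_0)\ge|E(\Gamma_0)|/2$. Both hardness claims follow. ∎

**Proposition 9.** A symmetrizable query has no twist.

*Proof.* Suppose that $B$ is a twist, ordered so that its ports $\sigma,\tau$ are increasing. Take optimal labellings $x,y$ with port values $(s,t)$ and $(t,s)$. Draw $z$ as in (1), and label each increasing port $\rho$ by $z_{\{x_\rho,y_\rho\}}$.

This defines a labelling. By (1), its expected cost is at most the optimum, so some outcome is optimal. But every outcome gives $\sigma$ and $\tau$ the same label, a contradiction. ∎

## 6. From fractional solutions to cells

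This section and the next prove the converse direction in the following form.

**Theorem 10.** Suppose that $Q$ has no twist. In every complex that has a fractional assignment, and for all costs $\varphi_v\in C(e_v)$, the fractional optimum is attained by an assignment.

A complex splits into independent parts according to the face $v|\emptyset$. We may therefore assume that it has a single node $o$ of arity zero.

**Lemma 11 (finite realization).** Let $\mu$ be a rational fractional assignment with $\mu_o$ concentrated on one type $r$. Then there are a database $X$ without endogenous facts, labellings $x^1,\dots,x^m$ of $X$, and rational distributions $\pi_v$ on the ports of $X$ of sort $e_v$, such that:

(i) restriction to $I$ carries $\pi_v$ to $\pi_{v|I}$;

(ii) for every $\sigma$ in the support of $\pi_v$, the list $x^1_\sigma,\dots,x^m_\sigma$ has empirical distribution $\mu_v$.

*Proof.* Let $m$ be a common denominator of $\mu$. Let $\Omega_v$ be the set of all $\omega=(v;t_1,\dots,t_m)$ whose list of types has empirical distribution $\mu_v$. Define $\omega|I\in\Omega_{v|I}$ componentwise. Permutations of $[m]$ act transitively on each $\Omega_v$ and commute with restriction. Hence restriction carries the uniform distribution on $\Omega_v$ to the uniform distribution on $\Omega_{v|I}$.

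*A finite structure.* Use a signature consisting of the exogenous symbols, $m$ copies of each endogenous symbol, and an $n_v$-ary marker $P_\omega$ for each $\omega\in\Omega_v$ with $n_v>0$. *Layer $i$* of a structure consists of its exogenous relations and the $i$-th copies of the endogenous relations.

Call a structure *good* if, in each layer $i$:

- every true 0-piece belongs to $r$;
- every tuple in $P_\omega$, where $\omega=(v;t_1,\dots,t_m)$, satisfies only pieces from $t_i$.

Goodness is $\mathcal F$-freeness for a finite set $\mathcal F$, since each possible violation is a match of a conjunctive query.

For each $\omega$, glue $H_{t_1},\dots,H_{t_m}$ along a common port $\sigma_\omega$, writing $H_{t_i}$ in layer $i$. Add the markers $P_{\omega|I}(\sigma_\omega|I)$ for all nonempty $I$. Let $N$ be the disjoint union of these structures.

By Lemma 2, $\sigma_\omega$ has profile $t_i$ in layer $i$ of its own part. The empty port has profile $r$ in every layer of every part, so taking the disjoint union changes no profile. Thus $N$ is good.

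For each $\omega$ and nonempty $I$, consider the map $\sigma_{\omega|I}\mapsto\sigma_\omega|I$. It preserves profiles in every layer. Since faces compose, it also preserves and reflects markers. So it is an isomorphism between induced substructures. Let $\mathcal P$ be the set of these maps.

*An infinite symmetric extension.* Take a copy $\{\gamma\}\times N$ for each $\gamma$ in the free group on $\mathcal P$. Identify $(\gamma p,a)$ with $(\gamma,p(a))$ for all $p\in\mathcal P$ and $a\in\operatorname{dom}p$.

This glues copies of $N$ along the edges of the Cayley tree. Each edge identifies isomorphic induced substructures, so each copy remains an induced substructure. By Lemma 2 and induction on finite subtrees, every port of every copy keeps its profile in each layer. Hence the union is good.

Left multiplication by $p$ is an automorphism of the union. For $a\in\operatorname{dom}p$, it sends $(1,a)$ to $(p,a)=(1,p(a))$, so it extends $p$.

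*A finite symmetric extension.* The Herwig–Lascar theorem now gives a finite good $N^*\supseteq N$ in which all members of $\mathcal P$ extend to automorphisms. In layer $i$ of $N^*$, the port $\sigma_\omega$ has profile exactly $t_i$. So do all its images under automorphisms.

Let $X$ be the exogenous reduct of $N^*$. Each layer $i$ is a safe enlargement of $X$, and Lemma 3(a) turns it into a labelling $x^i$. By maximality, $x^i_{\gamma\sigma_\omega}=t_i$ for every $\gamma\in\mathrm{Aut}(N^*)$.

Let $\pi_v$ be the distribution of $\gamma\sigma_\omega$, for independent uniform $\gamma\in\mathrm{Aut}(N^*)$ and $\omega\in\Omega_v$. Then (ii) holds. Property (i) holds because $\sigma_\omega|I$ and $\sigma_{\omega|I}$ lie in the same orbit, and $\omega|I$ is uniform on $\Omega_{v|I}$. ∎

A *cell system* is a family of cells $S_v\subseteq T(e_v)$ such that restriction to $I$ maps $S_v$ onto $S_{v|I}$, for all $v$ and $I$.

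**Lemma 12.** There is a cell system such that every assignment with all $x_v\in S_v$ attains the fractional optimum for $\varphi$.

*Proof.* Put $\psi_v=\varphi_v+\varepsilon g_v$, with $g_v$ interior and $\varepsilon>0$ rational. The polytope of fractional assignments has finitely many vertices. So, for small $\varepsilon$, every $\psi$-optimal point is $\varphi$-optimal.

Every fractional assignment is a convex combination of those obtained by conditioning all its distributions on the value of $t|\emptyset$. Hence some $\psi$-optimal point is concentrated at $o$ on a single type $r$. Add $f_{H_r}$ to $\psi_o$. Now all $\psi$-optimal points are concentrated on $r$ at $o$, they are still $\varphi$-optimal, and every $\psi_v$ is interior.

Let $\mu$ be the average of the $\psi$-optimal vertices, let $\theta$ be its $\psi$-cost, and put $S_v=\operatorname{supp}\mu_v$. Restriction maps $S_v$ onto $S_{v|I}$, and every $\psi$-optimal point is supported within these sets.

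If an assignment $x$ has all $x_v\in S_v$, then $(1+\delta)\mu-\delta x$ is a fractional assignment for small $\delta>0$. Its $\psi$-cost is at least $\theta$, so that of $x$ is at most $\theta$. Thus $x$ is optimal for $\psi$, and hence for $\varphi$.

It remains to show that each $S_v$ is a cell. Apply Lemma 11 to $\mu$. For a labelling $y$ of $X$, put
$$\Psi(y)=\sum_u\mathbb E_{\sigma\sim\pi_u}\,\psi_u(y_\sigma).$$
By (i), the distributions of $y_\sigma$ for $\sigma\sim\pi_u$ form a fractional assignment of $\psi$-cost $\Psi(y)$. So $\Psi(y)\ge\theta$, and equality forces $y_\sigma\in S_u$ for all $\sigma\in\operatorname{supp}\pi_u$. By (ii), the values $\Psi(x^i)$ have average $\theta$, so each of them equals $\theta$.

Fix $v$ and $\sigma\in\operatorname{supp}\pi_v$, and define
$$g(t)=\min\{\Psi(y):y_\sigma=t\}.$$
The types $x^i_\sigma$ exhaust $S_v$, so the minimizers of $g$ are exactly $S_v$. Separate the term of $\Psi$ indexed by $(v,\sigma)$ and apply Lemma 4(a) to the other terms. This gives $g=\pi_v(\sigma)\psi_v+g'$ with $g'\in C(e_v)$. Hence $g$ is interior. ∎

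## 7. Shrinking the cells

**Lemma 13.** Suppose that $Q$ has no twist. Every cell system that does not consist of singletons contains a strictly smaller cell system.

*Proof.* Choose a node $w$ of least arity with $|S_w|>1$.

Say that a switch $\beta=(s,t)$ *survives on* $I$ if $s|I\ne t|I$. Let $(G,\sigma)$ be a gadget whose minimizers are $s$ and $t$. We use the following observation.

$(*)$ If $\beta$ survives on both $J$ and $I$, then $G$, with ports $\sigma|J$ and $\sigma|I$, is a bridge linking $\beta|J$ to $\beta|I$. In particular, these restrictions are switches.

We will construct functions $h_v\in V(e_v)$ such that $h_w$ is not constant on $S_w$, and
$$\operatorname{sgn}\Delta h_v(\beta)=\operatorname{sgn}\Delta h_{v|I}(\beta|I) \tag{3}$$
for every switch $\beta$ in $S_v$ that survives on $I$.

**Such functions suffice.** Let $S'_v$ be the set of maximizers of $h_v$ on $S_v$. It is a cell by Lemma 5(a), and $S'_w\ne S_w$. We check that restriction maps $S'_v$ onto $S'_{v|I}$.

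Let $s\in S'_v$, and suppose $s|I\notin S'_{v|I}$. Since $S_v$ maps onto $S_{v|I}$, the type $s$ does not maximize $t\mapsto h_{v|I}(t|I)$ on $S_v$. This function lies in $V(e_v)$ by Lemma 4(b). Lemma 5(b) gives a switch $(s,t)$ in $S_v$ that increases it. This switch survives on $I$, so by (3) it increases $h_v$, a contradiction.

Conversely, let $r\in S'_{v|I}$. Among the $s\in S_v$ with $s|I=r$, choose one maximizing $h_v$. If $s\notin S'_v$, some switch $(s,t)$ in $S_v$ increases $h_v$. By the choice of $s$, it survives on $I$. Then (3) gives $h_{v|I}(t|I)>h_{v|I}(r)$, a contradiction.

**Construction.** Call a bridge *proper* if some element of its first port is not in its second port. Write $\alpha\Rightarrow\beta$ if a proper bridge links $\alpha$ to $\beta$. If $B$ is proper, then so is every composite $BB'$.

*Case 1: no switch $\alpha$ in $S_w$ satisfies $\alpha\Rightarrow\beta$ for any $\beta$.*

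By Lemma 4(c), choose $h\in V(e_w)$ that is not constant on $S_w$. Put
$$h_v(t)=\sum_{J:\ v|J=w}h(t|J).$$
Then $h_v\in V(e_v)$ and $h_w=h$.

Let $\beta$ be a switch in $S_v$ surviving on $I$. If the summand indexed by $J$ changes along $\beta$, then $\beta$ survives on $J$. This forces $J\subseteq I$, because otherwise $(*)$ gives $\beta|J\Rightarrow\beta|I$. The summands with $J\subseteq I$ add up to $h_{v|I}(t|I)$. So $\Delta h_v(\beta)=\Delta h_{v|I}(\beta|I)$, which proves (3).

*Case 2: some switch $\alpha=(a,b)$ in $S_w$ satisfies $\alpha\Rightarrow\beta$ for some $\beta$.*

Fix this $\alpha$. We have three facts.

- **(A)** $\alpha\Rightarrow\alpha$. Compose the given bridge with its reverse.
- **(B)** No $\beta$ satisfies both $\alpha\Rightarrow\beta$ and $\alpha\Rightarrow\bar\beta$. Otherwise the first bridge, followed by the reverse of the second, is a twist.
- **(C)** If a switch $\beta$ survives on $I$, then $\alpha\Rightarrow\beta$ if and only if $\alpha\Rightarrow\beta|I$. Compose with a bridge from $(*)$.

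Fix a node $v$. For each switch $\beta=(s,t)$ in $S_v$ with $\alpha\Rightarrow\beta$, choose a proper linking bridge and stretch it by Lemma 6. Let $f$ be the resulting cost function.

We claim that $f$ is finite on $S_w\times S_v$. Let the overlap occupy positions $J$ in the first port and $J'$ in the second. Properness gives $|J'|=|J|<n_w$. By the choice of $w$, both $S_{w|J}$ and $S_{v|J'}$ are singletons. They contain the same type, because $f(a,s)$ is finite. So every pair in $S_w\times S_v$ agrees on the overlap, and Lemma 6 proves the claim.

Add a large multiple of $f_{H_a}$ at the first port and minimize over that port. By Lemma 4, this gives a member of $C(e_v)$ that agrees with $f(a,\cdot)$ on $S_v$. Do the same for $b$ and subtract. We obtain $h_\beta\in V(e_v)$ that agrees with $f(a,\cdot)-f(b,\cdot)$ on $S_v$.

For any switch $\beta'=(s',t')$ in $S_v$,
$$\Delta h_\beta(\beta')=f(a,t')+f(b,s')-f(a,s')-f(b,t').$$
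This is positive for $\beta'=\beta$, since the bridge links $\alpha$ to $\beta$. Whenever it is positive, Lemma 7 gives $\alpha\Rightarrow\beta'$.

Let $h_v$ be the sum of all these functions $h_\beta$, or zero if there are none. For every switch $\beta'$ in $S_v$,
$$\Delta h_v(\beta')>0\quad\text{if and only if}\quad\alpha\Rightarrow\beta'. \tag{4}$$
Indeed, if the sum increases, then some summand does, and so $\alpha\Rightarrow\beta'$. Conversely, if $\alpha\Rightarrow\beta'$, then the summand $h_{\beta'}$ increases. No summand decreases, since that would give $\alpha\Rightarrow\overline{\beta'}$, contrary to (B).

Applying (4) and (C) to a switch and to its reverse gives (3). By (A) and (4), $\Delta h_w(\alpha)>0$, so $h_w$ is not constant on $S_w$. ∎

**Proof of Theorem 10.** Start with the system from Lemma 12, and apply Lemma 13 until all cells are singletons. These form an assignment, which is optimal by Lemma 12. ∎

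**Proof of Theorem 1.** If $Q$ has a twist, then Proposition 8 gives hardness, and Proposition 9 shows that $Q$ is not symmetrizable.

Suppose that $Q$ has no twist. The costs in $\mathrm{LP}(G)$ lie in the sets $C(e)$ by Lemma 4(b). By Theorem 10 and Lemma 3(c), its value is $\mathrm{res}(G)$.

To see that $Q$ is symmetrizable, consider the pair complex. The uniform distributions on the pairs $\{s,t\}$ form a fractional assignment. Take any nonnegative rational weights $c_{v,A}$, and put $\varphi_v(t)=\sum_A c_{v,A}[A\notin t]$. By Theorem 10, some assignment costs no more than this fractional assignment. As this holds for all weights, the finite minimax theorem gives a distribution on assignments that satisfies all inequalities (1) simultaneously.

Decidability was shown in Section 3. ∎

In the tractable case, an optimal deletion set can also be found in polynomial time. An endogenous fact belongs to some optimal set exactly when removing it lowers resilience by its multiplicity, so one can remove such facts one at a time.

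## 8. Consequences and limits

### Constants

Theorem 1 extends to queries with constants by a standard translation. For each relation symbol and each way of filling some of its positions with constants of $Q$, introduce a symbol for the remaining positions. Expand each disjunct according to which variables equal which constants.

A symbol with no remaining position is made unary, with a fresh variable at each occurrence. Its facts then act together as one fact with their total multiplicity. The two resilience problems are equivalent. We call $Q$ symmetrizable if its translation is.

### Minimum-cost abduction

Fix a non-recursive, range-restricted, function-free Horn program $R$ with no abducible predicate in a head. Fix a finite set $\mathcal C$ of denial constraints $\forall\bar x\,\neg(A_1\wedge\dots\wedge A_l)$, where the $A_i$ are relational atoms. Unfolding $R$ turns "some constraint is violated" into a UCQ $Q_{R,\mathcal C}$ over the abducible predicates, all taken to be endogenous. We exclude the trivial case in which $R$ alone violates $\mathcal C$.

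The input is a set $B$ of abducible facts with positive integer deletion penalties, and an observation $O$ of at most $b$ ground atoms, where $b$ is fixed. As in [1], an *explanation* is a pair $(E,F)$ of disjoint finite sets of abducible facts, with $F\subseteq B$, such that the least model of $R\cup((B\cup E)\setminus F)$ satisfies $O$ and $\mathcal C$. Its cost is $|E|$ plus the total penalty of $F$. Penalties in abductive logic programming are studied in [11].

**Corollary 14.** Deciding whether an explanation of at most a given cost exists is in P if $Q_{R,\mathcal C}$ is symmetrizable, and is NP-complete otherwise.

*Proof.* For $O=\emptyset$, insertions never help, and the problem is $\mathrm{RES}(Q_{R,\mathcal C})$. This gives hardness.

In general, a derivation of $O$ uses a set $W$ of boundedly many abducible facts, and insertions outside $W$ can be dropped. This gives membership in NP. In the symmetrizable case, enumerate the sets $W$ of this bounded size that derive $O$. There are polynomially many up to renaming new constants. For each, insert $W\setminus B$, give the facts of $W$ a multiplicity exceeding the budget, and compute resilience. Accept if, for some $W$, the result plus $|W\setminus B|$ is within the budget. ∎

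### The choice of linear program

The simpler relaxation of [4], with one variable per fact and one covering inequality per match, cannot replace $\mathrm{LP}(G)$.

Consider $\exists x,y,z\,(R(x,y,z)\wedge R(y,z,x))$. Its resilience is in P, since every match lies among the at most three rotations of one fact. On the three rotations of $R(a,b,c)$, resilience is $2$, while that relaxation has value $3/2$.

### Set semantics

The tractable half of Theorem 1 also holds under set semantics. The hard half uses multiplicities, and we do not classify set semantics. For UCQs, such a classification would have to contain the Bulatov–Zhuk dichotomy for constraint satisfaction problems (CSPs) [12, 13].

**Proposition 15.** For every finite structure $\mathbb B$ of finite signature on $\{1,\dots,n\}$, $n\ge2$, there is a UCQ without exogenous symbols whose resilience problem under set semantics is polynomial-time Turing equivalent to the CSP of $\mathbb B$ with constants.

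*Proof.* Take the disjunct $\bigwedge_i A_i(z,x)$. For each relation $R$ of $\mathbb B$ and each tuple $(i_1,\dots,i_r)\notin R$, add the disjunct
$$Z(z)\wedge R'(z,x_1,\dots,x_r)\wedge\bigwedge_j\bigwedge_{i\ne i_j}A_i(z,x_j).$$
All variables are existentially quantified.

The problem splits according to the first entry $z$ of each fact. Fix $z$, and let $u$ be the number of elements $x$ for which all $n$ facts $A_i(z,x)$ are present. At least $u$ deletions are needed. At most $u+1$ suffice, since one may also delete $Z(z)$, and $u$ suffice if $Z(z)$ is absent.

A solution of size $u$ deletes exactly one fact $A_i(z,x)$ for each of these $u$ elements. Read this as giving $x$ the value $i$. Treat an element lacking only $A_i$ in the input as the constant $i$, and discard $R'$-facts on elements lacking two or more of the $A_i$. If $Z(z)$ is present, then $u$ deletions suffice exactly when the resulting CSP instance is satisfiable. Every instance with constants arises in this way. ∎
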